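\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\bF}{\mathbb{F}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\urho}{\overline{\rho}}
\newcommand{\lrho}{\underline{\rho}}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\rk}{rk}

\numberwithin{equation}{section}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{cons}[equation]{Construction}

\newcommand{\term}[1]{\textit{#1}}

\begin{document}

\title{Koszul Duality and Exponential Growth in Free Loop Homology}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that the mod $p$ homology of the free loop space of a
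rationally hyperbolic finite complex grows exponentially for all large
primes $p$.  As a consequence, the number of closed geodesics grows
exponentially for every bumpy metric on a rationally hyperbolic closed
manifold.
\end{abstract}

\maketitle

\section*{Introduction}

Gromov~\cite{Gromov} discovered that the homology of the free loop
space $LM$ of a simply connected closed Riemannian manifold $M$ bounds
from below the number $\mathcal{N}(t)$ of geometrically distinct
closed geodesics of length at most $t$.  His estimate applies when the
metric is \term{bumpy}, meaning that all closed geodesics and their
iterates are nondegenerate, and it holds for homology with
coefficients in any field.  (We recall the sharper form due to
Ballmann-Ziller~\cite{BallmannZiller} in
Section~\ref{sec:rational}.)  Gromov expected the Betti numbers of
$LM$, and therefore $\mathcal{N}(t)$, to grow exponentially for most
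manifolds.

Rational homotopy theory made this expectation precise.  A simply
connected finite complex $X$ is \term{rationally hyperbolic} when
$\pi_{*}X\otimes\bQ$ is infinite dimensional.  In that case the Betti
numbers of the based loop space $\Omega X$ grow
exponentially~\cite[\S33]{FHT-Book}, and
Vigu\'e-Poirrier~\cite{Vigue} conjectured that the rational Betti
numbers of $LX$ do as well.  The corresponding prediction for closed
geodesics is usually called Gromov's conjecture;
see~\cite[Ch.~5]{FOT}.  Exponential growth has been proved for wedges
of spheres by Vigu\'e-Poirrier~\cite{Vigue}, for coformal spaces and
nontrivial connected sums by
Lambrechts~\cite{Lambrechts-Coformal,Lambrechts-Sum}, and for further
classes of spaces by F\'elix-Halperin-Thomas~\cite{FHT-Free} and
Huang-Theriault~\cite{HuangTheriault}.  Each of these results needs a
structural hypothesis on the space.  The following theorem, proved in
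Section~\ref{sec:rational}, settles the geometric conjecture for bumpy
metrics with no such hypothesis.

\begin{main}\label{main:geodesics}
Let $M$ be a simply connected closed manifold that is rationally
hyperbolic.  For every bumpy Riemannian metric on $M$ there is a $c>0$
such that $\mathcal{N}(t)\geq e^{ct}$ for all sufficiently large $t$.
\end{main}

Contreras~\cite{Contreras} proved by a perturbation argument that on
any closed manifold of dimension at least two, an open and dense set
of metrics has exponentially many closed geodesics.
Theorem~\ref{main:geodesics} is of a different kind: it applies to each
given bumpy metric, and the growth is forced by the topology.  We
obtain it by working over a finite field, where we can prove the
analogue of Vigu\'e-Poirrier's conjecture.  This is also done in
Section~\ref{sec:rational}.

\begin{main}\label{main:hyperbolic}
Let $X$ be a simply connected finite complex that is rationally
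hyperbolic.  There is a $c>0$ such that for all but finitely many
primes $p$,
\[
\liminf_{N\to\infty}\ \frac1N\log\sum_{i\leq N}\dim H_{i}(LX;\bF_{p})\geq c.
\]
\end{main}

In particular, the minimal number of generators of
$\bigoplus_{i\leq N}H_{i}(LX;\bZ)$ grows exponentially in $N$.  To our
knowledge, no exponential lower bound valid for all rationally
hyperbolic complexes was previously available with any coefficients.
We do not prove Vigu\'e-Poirrier's conjecture itself.  The classes we
construct depend on $p$ and may all come from torsion.  We also make no
claim about degenerate metrics.

For a single prime, the relevant hypothesis is on the cochain algebra.
We say that $X$ is \term{$p$-commutative} when $C^{*}(X;\bF_{p})$ is
connected to a commutative dg algebra by a chain of quasi-isomorphisms
of dg algebras.  By a theorem of Anick~\cite{Anick}, this holds
whenever $p\geq\dim X$.  The next theorem, proved in
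Section~\ref{sec:invariants}, applies equally to spaces whose loop
homology grows only because of torsion.

\begin{main}\label{main:modp}
Let $p$ be an odd prime and let $X$ be a simply connected
$p$-commutative finite complex.  Then
$\limsup \frac1N\log\sum_{i\leq N}\dim H_{i}(LX;\bF_{p})$ is positive
if and only if
$\limsup \frac1N\log\sum_{i\leq N}\dim H_{i}(\Omega X;\bF_{p})$ is
positive.
\end{main}

Our argument can be interpreted in terms of the
derived Koszul duality between the cochains
on $X$ and the chains on $\Omega X$.  Keller~\cite{Keller},
F\'elix-Menichi-Thomas~\cite{FMT}, and Blumberg-Mandell~\cite{BM}
developed the principle that the Hochschild invariants of string
topology can be computed on either side of this duality.  In our setting,
the cochain side is finite and commutative, and it
gives a small multiplicative model for $LX$.  In that model the loop
side acts on $H^{*}(\Omega X;\bF_{p})$ through finitely many
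derivations, and every class killed by these derivations contributes
to $H^{*}(LX;\bF_{p})$.

The problem is then to find many such classes.  In characteristic $p$,
the elements of $H^{*}(\Omega X;\bF_{p})$ of degree at most $n$
generate a finite dimensional algebra.  Multiplying by its top class
makes the action linear on the generators in a window of degrees just
above $n$.  The use of a top class goes back to the proof by
Vigu\'e-Poirrier and Sullivan~\cite{VigueSullivan} that the rational
Betti numbers of $LX$ are unbounded when $H^{*}(X;\bQ)$ needs at least
two generators; Halperin and Vigu\'e-Poirrier~\cite{HalperinVigue}
extended that theorem to large characteristic.  The new step is to
take $n$ large and the window of width proportional to $n$.  The loop
side then acts on polynomials in the window through a finite
dimensional algebra, whose dimension is negligible next to the number
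of those polynomials.

The same classes also detect Hochschild cohomology, which is the
object studied in~\cite{BM}.  We prove the following theorem together
with the previous two.

\begin{main}\label{main:hh}
Theorems~\ref{main:hyperbolic} and~\ref{main:modp} remain true when
$H_{i}(LX;\bF_{p})$ is replaced by the Hochschild cohomology group
$HH^{-i}(C_{*}(\Omega X;\bF_{p}))$.
\end{main}

\subsection*{Conventions}

Throughout, $p$ is an odd prime, $k=\bF_{p}$, and cohomology has
coefficients in $k$ unless others are shown.  Commutativity and
derivations are meant in the graded sense.  We write $\Lambda V$ for
the free commutative algebra on $V$, and a superscript $+$ denotes the
part of positive degree.  For a nonzero, non-negatively graded vector
space $E$ of finite type, the \term{upper} and \term{lower growth
rates} are
\[
\urho(E)=\limsup_{N\to\infty}\frac1N\log\dim E^{\leq N},\qquad
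\lrho(E)=\liminf_{N\to\infty}\frac1N\log\dim E^{\leq N}.
\]
The growth rates of a graded set are those of its span.

\section{The Hochschild complex and the action of the Koszul dual}
\label{sec:model}

In this section we build a model for the cochains on $LX$ and extract
from it the derivations used in the rest of the paper.  Fix a simply
connected $p$-commutative finite complex $X$.  We assume that its
reduced cohomology is nonzero, since otherwise
Theorem~\ref{main:modp} is trivial.

The usual degree-by-degree construction, which works over any
field~\cite[\S7]{Halperin}, gives a \term{minimal model} for $X$.  This
is a commutative dg algebra $(\Lambda V,d)$, weakly equivalent to
$C^{*}X$ as a dg algebra, with $V$ of finite type and concentrated in
degrees at least $2$, and with $dV$ decomposable.  Choose a basis
$v_{1},v_{2},\dots$ of $V$ in order of nondecreasing degree, and let
$V_{i}$ be the span of $v_{1},\dots,v_{i}$; then
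$dv_{i}\in\Lambda V_{i-1}$.

Let $\bar v_{i}$ be a new variable of degree $|v_{i}|-1$.  Let
$\Gamma\bar v_{i}$ be the exterior algebra on $\bar v_{i}$ when this
degree is odd and the divided power algebra when it is even.  We denote
its basis by $\gamma_{j}(\bar v_{i})$, with $j\leq1$ in the odd case.
Write $\Gamma\bar V_{i}$ and $\Gamma\bar V$ for the tensor products of
these algebras.

The following resolution is of the type used in~\cite{HalperinVigue}.
We include the proof because everything depends on part~(ii).  The
variables are adjoined as in Tate~\cite{Tate}, and the argument
for~(ii) follows Gulliksen~\cite{Gulliksen}.

\begin{prop}\label{prop:resolution}
There is a differential $D$ making
$P=\Lambda V\otimes\Lambda V\otimes\Gamma\bar V$ a commutative dg
algebra over $\Lambda V\otimes\Lambda V$, with the following
properties.
\begin{enumerate}
\item[(i)] The map $\mu\colon P\to\Lambda V$ that multiplies the first
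two factors and kills $(\Gamma\bar V)^{+}$ is a quasi-isomorphism of
dg algebras.
\item[(ii)] $D(\Gamma\bar V)\subset
(\Lambda V\otimes\Lambda V)^{+}\otimes\Gamma\bar V$.
\end{enumerate}
\end{prop}

\begin{proof}
For $x\in\Lambda V$, write $x'=x\otimes1$ and $x''=1\otimes x$.  We
define $D$ on
$P_{i}=\Lambda V_{i}\otimes\Lambda V_{i}\otimes\Gamma\bar V_{i}$ by
induction on $i$, so that~(i) and~(ii) hold for $V_{i}$, and then take
the union.

Put $v=v_{i}$.  The kernel of $\mu$ on $P_{i-1}$ is acyclic and
contains the cocycle $(dv)'-(dv)''$.  Choose $y$ in this kernel with
$Dy=(dv)'-(dv)''$.  Then $z=v'-v''-y$ is a cocycle with $\mu(z)=0$, and
we set
\[
D\gamma_{j}(\bar v)=z\,\gamma_{j-1}(\bar v).
\]
Using $z$ as a generator in place of $v'$ gives an isomorphism of dg
algebras
\[
P_{i}\cong(P_{i-1}\otimes\Lambda v'')\otimes(\Lambda z\otimes\Gamma\bar v).
\]
The second factor has cohomology $k$.  Filtering by powers of $v''$
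shows that $\mu$ maps the first factor quasi-isomorphically to
$\Lambda V_{i}$.  This proves~(i).

For~(ii) it suffices to show that the component $y_{0}$ of $y$ in
$k\otimes k\otimes\Gamma\bar V_{i-1}$ is zero.  Divide $P_{i-1}$ by the
dg ideal generated by the $v_{l}''$ and the products $v_{l}'v_{m}'$.
The quotient is $(k\oplus V_{i-1})\otimes\Gamma\bar V_{i-1}$.  By~(ii)
for $V_{i-1}$, its differential vanishes on
$V_{i-1}\otimes\Gamma\bar V_{i-1}$ and takes
$g\in\Gamma\bar V_{i-1}$ to an element of the form
$\sum_{l}v_{l}\otimes\partial_{l}g$.  Since $dv$ is decomposable, $Dy$
vanishes in the quotient, and so $\partial_{l}y_{0}=0$ for every $l$.

Suppose that $y_{0}\neq0$.  It has positive degree, so there is a last
variable $\bar v_{l}$ occurring in it.  For $g\in\Gamma\bar V_{l-1}$,
the construction of $D$ gives
\[
\partial_{l}g=0,\qquad
\partial_{l}\bigl(g\,\gamma_{j}(\bar v_{l})\bigr)
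=\pm g\,\gamma_{j-1}(\bar v_{l})\quad(j\geq1).
\]
Hence $\partial_{l}y_{0}\neq0$, a contradiction.
\end{proof}

By~(ii), $D$ lowers the degree of the factor $\Gamma\bar V$.  Thus $P$
is a semifree resolution of the diagonal bimodule $\Lambda V$.

\begin{cons}\label{cons:theta}
Let $\tau$ be the top degree in which $H^{*}X$ is nonzero.  Let $A$ be
the quotient of $\Lambda V$ by the acyclic ideal spanned by all
elements of degree greater than $\tau$ and a complement to the cocycles
in degree $\tau$.  Then $A$ is finite dimensional, with $A^{0}=k$ and
$A^{1}=0$.  Put $H=\Gamma\bar V$ and form the commutative dg algebra
\[
A\otimes_{\Lambda V\otimes\Lambda V}P=A\otimes H.
\]
Choose a homogeneous basis $a_{1},\dots,a_{s}$ of $A^{+}$.  By
Proposition~\ref{prop:resolution}(ii), there are linear operators
$\theta_{1},\dots,\theta_{s}$ on $H$ such that
\[
D(1\otimes h)=\sum_{i=1}^{s}a_{i}\otimes\theta_{i}h.
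\]
We write $H^{\theta}$ for the intersection of their kernels.
\end{cons}

The Leibniz rule for $D$ shows that $\theta_{i}$ is a derivation.  Its
degree is $1-|a_{i}|$, which is negative.  The chain map
$A\otimes H\to A$ induced by $\mu$ shows that $\theta_{i}$ takes values
in $H^{+}$.

These derivations are the loop side of the Koszul duality.  The cobar
construction on the dual of $A$ is a model for $C_{*}(\Omega X)$, and
it is freely generated by elements dual to the $a_{i}$.  The equation
$D^{2}=0$ says that the $\theta_{i}$ (with suitable signs) define an
action of this dg algebra on $H$, and $H^{\theta}$ is the space of
invariants.

\begin{prop}\label{prop:detect}
There is an isomorphism of graded vector spaces
$H\cong H^{*}(\Omega X)$.  Let $E$ be either $H^{*}(LX)$ or the graded
vector space with $E^{i}=HH^{-i}(C_{*}(\Omega X))$ for $i\geq0$.  Then
\[
\lrho(H^{\theta})\leq\lrho(E)\qquad\text{and}\qquad
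\urho(H^{\theta})\leq\urho(E)\leq\urho(H),
\]
where we assign growth rate $0$ to the zero vector space.
\end{prop}

\begin{proof}
The complex $k\otimes_{\Lambda V\otimes\Lambda V}P$ is $H$ with zero
differential.  It computes $\Tor^{\Lambda V}(k,k)$, which is
$H^{*}(\Omega X)$ by the Eilenberg-Moore theorem.

The complex $A\otimes H$ computes the Hochschild homology of
$\Lambda V$, and hence of $C^{*}X$.  By the theorem of
Jones~\cite{Jones}, this is $H^{*}(LX)$.  For $h\in H^{\theta}$, the
element $1\otimes h$ is a cocycle, and the chain map $A\otimes H\to H$
takes it to $h$.  Therefore
\[
\dim(H^{\theta})^{i}\leq\dim H^{i}(LX)\leq\dim(A\otimes H)^{i},
\]
which proves the inequalities in the first case.

The complex $\Hom_{A}(A\otimes H,A)$ computes $HH^{*}(C^{*}X)$, which is
isomorphic to $HH^{*}(C_{*}(\Omega X))$ by~\cite{FMT}.  This gives
$\urho(E)\leq\urho(H)$ in the second case.  Choose $a\in A^{\tau}$ and
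a functional $\lambda$ on $A$ that vanishes on coboundaries and in all
other degrees, with $\lambda(a)=1$.  The line $ka$ is a dg ideal of
$A$.  Up to a shift by $\tau$, we get chain maps
\[
\Hom(H,k)=\Hom_{A}(A\otimes H,ka)\longrightarrow\Hom_{A}(A\otimes H,A)
\longrightarrow\Hom(H^{\theta},k),
\]
where the second map evaluates on the cocycles $1\otimes h$ and applies
$\lambda$.  The outer complexes have zero differential, and the
composite is surjective.  So
$\dim HH^{\tau-i}(C^{*}X)\geq\dim(H^{\theta})^{i}$, which gives the
remaining inequalities.
\end{proof}

\section{Invariants of derivations and the proof of
Theorem~\ref{main:modp}}\label{sec:invariants}

Proposition~\ref{prop:detect} reduces our theorems to a question about
derivations.  This section states the answer and gives its first
application.  The characteristic enters through the following feature
of the algebra $H$.

\begin{defn}
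Let $Z$ be a nonempty set graded in positive degrees and finite in each
degree.  The \term{truncated free algebra} on $Z$ is the tensor product
of the algebras $k[z]/(z^{p})$ for $z\in Z$ of even degree and the
exterior algebras $\Lambda z$ for $z\in Z$ of odd degree.
\end{defn}

A divided power algebra on an element $x$ of even degree is the
truncated free algebra on the elements $\gamma_{p^{r}}(x)$, $r\geq0$.
Thus the algebra $H$ of Construction~\ref{cons:theta} is truncated
free, on a set $Z$ that contains every $\bar v_{i}$.

\begin{lem}\label{lem:rate}
If $H$ is the truncated free algebra on $Z$, or the free commutative
algebra on $Z$ over any field, then $\urho(H)=\urho(Z)$.
\end{lem}

\begin{proof}
Clearly $\urho(Z)\leq\urho(H)$.  For $0<x<e^{-\urho(Z)}$, the series
$\sum_{z}x^{|z|}$ converges.  Hence so does the product
$\prod_{z}(1-x^{|z|})^{-1}$, which dominates the Poincar\'e series of
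$H$ coefficient by coefficient.
\end{proof}

The next theorem is our main technical result.  Its proof occupies
Section~\ref{sec:pfcount}.

\begin{thm}\label{thm:count}
Let $H$ be the truncated free algebra on $Z$.  Let
$\theta_{1},\dots,\theta_{s}$ be derivations of $H$ of negative degree
with values in $H^{+}$, and let $H^{\theta}$ be their common kernel.
Suppose that $0<\urho(Z)<\infty$, and let $0<\epsilon\leq1$ satisfy
$\epsilon\log(s+1)\leq\urho(Z)$.  Then
\[
\urho(H^{\theta})\geq\urho(Z)-\frac{\urho(Z)}{1+\epsilon}
\qquad\text{and}\qquad
\lrho(H^{\theta})\geq\lrho(Z)-\frac{\urho(Z)}{1+\epsilon}.
\]
\end{thm}

\begin{proof}[Proof of Theorem~\ref{main:modp} and the corresponding
part of Theorem~\ref{main:hh}]
Let $E$ be as in Proposition~\ref{prop:detect}.  If $\urho(E)>0$, then
that proposition gives $\urho(H)>0$.

Conversely, suppose that $\urho(H)>0$.  The bar construction on $A$
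computes $H$, so $\dim H^{\leq N}\leq(s+1)^{N}$.  By
Lemma~\ref{lem:rate}, $0<\urho(Z)\leq\log(s+1)$.  We can therefore
apply Theorem~\ref{thm:count} with $\epsilon=\urho(Z)/\log(s+1)$, and
it gives $\urho(E)\geq\urho(H^{\theta})>0$.
\end{proof}

\section{From rational to mod $p$ growth (Proof of
Theorems~\ref{main:geodesics} and~\ref{main:hyperbolic})}
\label{sec:rational}

To bound the lower growth rate using Theorem~\ref{thm:count}, we need
$\lrho(Z)$ to be close to $\urho(Z)$.  We show in this section that for
large $p$ both are close to a rational invariant.

Fix a simply connected, rationally hyperbolic finite complex $X$ with
$\nu$ cells.  F\'elix-Halperin-Thomas~\cite{FHT-Annals} prove that
there is a number $0<\alpha<\infty$ such that
\[
\sum_{i=n+2}^{n+\dim X}\rk\pi_{i}X=e^{(\alpha+o(1))n}
\qquad\text{as }n\to\infty.
\]
In particular,
\begin{equation}\label{eq:alpha}
\lrho(\pi_{*}X\otimes\bQ)=\urho(\pi_{*}X\otimes\bQ)=\alpha.
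\end{equation}
By the Milnor-Moore theorem and Lemma~\ref{lem:rate}, $\alpha$ is also
the upper growth rate of $H^{*}(\Omega X;\bQ)$.

We begin with the lower bound on $Z$.

\begin{prop}\label{prop:lower}
If $p\geq\dim X$, then $X$ is $p$-commutative and has a minimal model
$\Lambda V$ with $\dim V^{n}\geq\rk\pi_{n}X$ for all $n$.  For this
model, $\lrho(Z)\geq\alpha$.
\end{prop}

\begin{proof}
In this range of primes, Anick~\cite{Anick} shows that
$C^{*}(X;\bZ_{(p)})$ is weakly equivalent as a dg algebra to a
commutative one.  By Halperin~\cite[\S\S7,10]{Halperin}, we can take
the latter to be $(\Lambda U,d)$, where $U$ is a free
$\bZ_{(p)}$-module of finite type in degrees at least $2$ and the
linear part $d_{0}$ of $d$ is divisible by $p$.  Reduction mod $p$
gives a minimal model with $V=U/p$.

The algebra $\Lambda U\otimes\bQ$ is the tensor product of a
contractible algebra and a minimal Sullivan algebra on
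$H(U\otimes\bQ,d_{0})$ \cite[14.9]{FHT-Book}, and it is weakly
equivalent to $C^{*}(X;\bQ)$.  By the Eilenberg-Moore theorem,
$H^{*}(\Omega X;\bQ)$ has the Poincar\'e series of the free commutative
algebra on $H(U\otimes\bQ,d_{0})$ with degrees lowered by one.  That
series determines the number of generators in each degree, so the
Milnor-Moore theorem gives
\[
\rk\pi_{n}X=\dim H^{n}(U\otimes\bQ,d_{0})\leq\dim V^{n}.
\]
The last statement follows from~\eqref{eq:alpha}, because $Z$ contains
the $\bar v_{i}$.
\end{proof}

The upper bound is a dg version of a familiar estimate for Betti
numbers over an Artinian local ring.  What matters is that the constant
does not depend on $p$.

\begin{prop}\label{prop:upper}
Suppose that $X$ is $p$-commutative, and let
$h(n)=\dim H^{\leq n}(\Omega X)$.  Then
$h(n+m)\leq2\nu\,h(n)h(m)$ for all $m,n\geq0$.  Consequently, for every
$n\geq1$,
\[
\urho(Z)=\urho(H)\leq\frac1n\log\bigl(2\nu\,h(n)\bigr).
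\]
\end{prop}

\begin{proof}
Setting the second copy of $V$ equal to zero in $P$ gives a semifree
resolution $R=\Lambda V\otimes H$ of $k$.  The submodule
$R_{n}=\Lambda V\otimes H^{\leq n}$ has a filtration by $h(n)$ shifted
copies of $\Lambda V$, so its cohomology has total dimension at most
$\nu h(n)$.  Let $Q=R/R_{n}$.  Then $H^{i}Q=0$ for $i\leq n$, and
$H^{i}Q\cong H^{i+1}R_{n}$ for $i>n$.

Choose a complement $C^{i}$ to the cocycles in each $Q^{i}$.  Since
$(\Lambda V)^{+}$ starts in degree $2$, the subspaces
$C^{i}\oplus Q^{>i}$ are dg submodules.  Each successive quotient is a
trivial module whose cohomology is a single $H^{i}Q$, and these
submodules are acyclic for large $i$.  So in the derived category, $Q$
is an iterated extension of at most $\nu h(n)$ copies of $k$, placed in
degrees greater than $n$.

On the other hand, $Q$ is semifree, and $k\otimes_{\Lambda V}Q$ is
$H^{>n}$ with zero differential.  Counting dimensions in degrees at
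most $n+m$ gives
\[
h(n+m)-h(n)\leq\nu\,h(n)h(m).
\]
This proves the first statement.  Iterating it gives
$h(rn)\leq(2\nu h(n))^{r}$, and the second statement follows by
Lemma~\ref{lem:rate}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main:hyperbolic} and the rest of
Theorem~\ref{main:hh}]
The groups $H_{i}(\Omega X;\bZ)$ are finitely generated.  So in any
fixed range of degrees, the mod $p$ and rational Betti numbers of
$\Omega X$ agree for all but finitely many $p$.

The Betti numbers of $\Omega X$ in degrees less than $\dim X$ determine
$\dim V^{n}$ for $n\leq\dim X$.  It follows that for all large $p$, the
number $s$ in Construction~\ref{cons:theta} is bounded by a constant
$s_{0}$ depending only on $X$.  Choose $0<\epsilon\leq1$ with
$\epsilon\log(s_{0}+1)\leq\alpha$, and then choose $n$ such that
\[
\frac1n\log\bigl(2\nu\dim H^{\leq n}(\Omega X;\bQ)\bigr)
\leq(1+\epsilon/2)\alpha.
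\]
For all large $p$, Propositions~\ref{prop:lower} and~\ref{prop:upper}
now give
\[
\alpha\leq\lrho(Z)\leq\urho(Z)\leq(1+\epsilon/2)\alpha.
\]
By Proposition~\ref{prop:detect} and Theorem~\ref{thm:count}, for
either choice of $E$ we have
\[
\lrho(E)\geq\lrho(H^{\theta})
\geq\alpha-\frac{1+\epsilon/2}{1+\epsilon}\,\alpha
\geq\frac{\epsilon\alpha}{4}.
\]
The right side is positive and independent of $p$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main:geodesics}]
The theorem of Gromov~\cite{Gromov} and
Ballmann-Ziller~\cite{BallmannZiller} states that for a bumpy metric on
a simply connected closed manifold $M$ and any field $F$, there are
constants $c_{1},c_{2}>0$ such that
\[
\mathcal{N}(t)\geq c_{1}\max_{i\leq c_{2}t}\dim H_{i}(LM;F)
\]
for all sufficiently large $t$.  Take $F=\bF_{p}$ for a prime to which
Theorem~\ref{main:hyperbolic} applies.  For large $t$, the maximum is
at least $e^{cc_{2}t/2}/(c_{2}t+1)$, where $c$ is the constant in that
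theorem.
\end{proof}

\section{Proof of Theorem~\ref{thm:count}}\label{sec:pfcount}

It remains to count invariants.  We first use a top class to pass from
$H$ to an algebra on which the derivations act linearly.  We then bound
the algebra of operators they generate there, and finally we choose the
parameters.

Keep the notation of Theorem~\ref{thm:count}, and let $\zeta(n)$ be the
number of elements of $Z$ of degree at most $n$.  Fix integers
$n<m\leq2n$.

\begin{cons}
Let $K$ be the subalgebra of $H$ generated by the $z\in Z$ with
$|z|\leq n$.  Let $W$ be the span of the $z\in Z$ with $n<|z|\leq m$,
and let $S$ be the subalgebra it generates.  We identify the subalgebra
generated by $K$ and $S$ with $K\otimes S$.  Let $\omega\in K$ be the
product of the odd generators of $K$ and the $(p-1)$st powers of its
even generators.
\end{cons}

The element $\omega$ spans the annihilator of $K^{+}$ in $K$, and
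\begin{equation}\label{eq:omega}
|\omega|\leq(p-1)\,n\,\zeta(n).
\end{equation}
Since the $\theta_{i}$ lower degree and take values in $H^{+}$, they
preserve $K$, $K^{+}$, and $K\otimes S$.  They therefore preserve the
ideal $K^{+}\otimes S$ and induce derivations $\bar\theta_{i}$ of the
quotient $S$.

\begin{prop}\label{prop:linear}
Each $\bar\theta_{i}$ preserves $W\subset S$.  Multiplication by
$\omega$ embeds the common kernel of the $\bar\theta_{i}$ in
$H^{\theta}$.
\end{prop}

\begin{proof}
For homogeneous $w\in W$, the element $\theta_{i}w$ has degree less
than $2n$ and has no constant term.  A product of two elements of $W$
has degree greater than $2n$.  So $\theta_{i}w$ lies in
$W+K^{+}\otimes S$, which proves the first statement.

For $x\in K^{+}$, both $x\omega$ and $(\theta_{i}x)\omega$ are zero, and
the Leibniz rule gives $x\,\theta_{i}\omega=0$.  Thus
$\theta_{i}\omega$ is a multiple of $\omega$.  Because it has smaller
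degree, it is zero.  Since $\omega$ annihilates $K^{+}\otimes S$, it
follows that
\[
\theta_{i}(\omega f)=\pm\,\omega\,\bar\theta_{i}f\qquad\text{for }f\in S.
\]
Finally, multiplication by $\omega$ is injective on $S$.
\end{proof}

Let $B$ be the unital algebra of operators on $S$ generated by the
$\bar\theta_{i}$.  The next bound depends only on the width $m-n$ of
the window, and not on the dimension of $W$.

\begin{prop}\label{prop:operators}
We have $\dim B\leq p^{b}$, where $b=(s+1)^{m-n}$.
\end{prop}

\begin{proof}
Let $T\subset\End(W)$ be the span of the nonempty products of the
restrictions of the $\bar\theta_{i}$ to $W$.  Each factor lowers
degree, so a product of $m-n$ or more factors is zero.  Hence
$\dim T\leq b$.

Every homogeneous $u\in T$ extends uniquely to a derivation
$\partial_{u}$ of $S$; the relations $z^{p}=0$ are respected because
the characteristic is $p$.  The $\bar\theta_{i}$ are among these
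derivations.  We have
\[
[\partial_{u},\partial_{u'}]=\partial_{[u,u']},\qquad
\partial_{u}^{\,p}=\partial_{u^{p}}\quad(u\text{ even}),\qquad
\partial_{u}^{\,2}=\partial_{u^{2}}\quad(u\text{ odd}),
\]
since in each identity the two sides are derivations that agree on $W$.

Let $u_{1},\dots,u_{r}$ be a homogeneous basis of $T$.  By induction on
length and on the number of inversions, these identities rewrite every
product of the $\partial_{u}$ as a linear combination of ordered
monomials $\partial_{u_{1}}^{\,e_{1}}\cdots\partial_{u_{r}}^{\,e_{r}}$
with $0\leq e_{l}<p$.  There are at most $p^{b}$ of these.
\end{proof}

\begin{prop}\label{prop:estimate}
For every $j\geq0$ and every $N\geq(p-1)n\zeta(n)+jm$,
\[
\dim(H^{\theta})^{\leq N}\geq p^{-b}\binom{\zeta(m)-\zeta(n)}{j}.
\]
\end{prop}

\begin{proof}
Let $S_{j}\subset S$ be the span of the monomials of length $j$ in the
generators.  It lies in degrees at most $jm$.  Counting square-free
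monomials shows that its dimension is at least the binomial coefficient
in the statement.  By Proposition~\ref{prop:linear}, it is a
$B$-module.

Let $I\subset S_{j}$ be the common kernel of the $\bar\theta_{i}$.  The
dual $S_{j}^{\vee}$ is a finite dimensional graded right $B$-module,
and
\[
S_{j}^{\vee}\Big/\sum_{i}S_{j}^{\vee}\bar\theta_{i}\cong I^{\vee}.
\]
The $\bar\theta_{i}$ all have negative degree, so the graded Nakayama
lemma shows that $S_{j}^{\vee}$ is generated by $\dim I$ elements.
Therefore $\dim S_{j}\leq p^{b}\dim I$ by
Proposition~\ref{prop:operators}.  By Proposition~\ref{prop:linear}
and~\eqref{eq:omega}, $\omega I$ is a subspace of
$(H^{\theta})^{\leq N}$ of dimension $\dim I$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:count}]
Fix $\gamma>\urho(Z)$.  For an integer $m$, put
$n=n(m)=\lceil m/(1+\epsilon)\rceil$.  For large $m$ we have
$0<m-n\leq\epsilon n\leq n$, so the preceding propositions apply.
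Given a large integer $N$, let $m$ be the largest integer with
$2me^{\gamma n(m)}\leq N$, and let $j=\lfloor N/(m+1)\rfloor$.  Every
large $m$ arises in this way from some $N$.  For large $N$ we have
\[
e^{\gamma n}\leq j\leq2e^{\gamma(n+1)},
\]
and $jm/N\to1$ as $N\to\infty$.

Because $\gamma>\urho(Z)$, we have $(p-1)n\zeta(n)\leq j$ for large
$N$.  Thus $N\geq(p-1)n\zeta(n)+jm$, as
Proposition~\ref{prop:estimate} requires.  The choice of $\epsilon$
gives
\[
b=(s+1)^{m-n}\leq e^{\urho(Z)n}\leq j.
\]

Now fix $\beta>\gamma/(1+\epsilon)$, and consider those $N$ for which
$\zeta(m)\geq e^{\beta m}$.  When such an $N$ is large, the number
$w=\zeta(m)-\zeta(n)$ satisfies $w\geq e^{\beta m}/2\geq j$.  Using
$\binom{w}{j}\geq(w/j)^{j}$ in Proposition~\ref{prop:estimate}, we get
\begin{align*}
\log\dim(H^{\theta})^{\leq N}
&\geq j\log(w/j)-b\log p\\
&\geq j\bigl(\beta m-\gamma n-O(1)\bigr)\\
&=N\Bigl(\beta-\frac{\gamma}{1+\epsilon}-o(1)\Bigr).
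\end{align*}

If $\beta<\urho(Z)$, the condition $\zeta(m)\geq e^{\beta m}$ holds for
infinitely many $m$, and so
$\urho(H^{\theta})\geq\beta-\gamma/(1+\epsilon)$.  If
$\beta<\lrho(Z)$, the condition holds for all large $m$, and the same
bound holds for $\lrho(H^{\theta})$.  Letting $\gamma$ decrease to
$\urho(Z)$ and $\beta$ increase to $\urho(Z)$ or $\lrho(Z)$ proves each
inequality of the theorem when its right side is positive.  Otherwise
the inequality is automatic, since $1\in H^{\theta}$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Anick}
D.~J. Anick, \emph{Hopf algebras up to homotopy}, J. Amer. Math. Soc.
\textbf{2} (1989), 417--453.

\bibitem{BallmannZiller}
W.~Ballmann and W.~Ziller, \emph{On the number of closed geodesics on a
compact Riemannian manifold}, Duke Math. J. \textbf{49} (1982),
629--632.

\bibitem{BM}
A.~J. Blumberg and M.~A. Mandell, \emph{$E_{2}$ structures and derived
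Koszul duality in string topology}, Algebr. Geom. Topol. \textbf{19}
(2019), 239--279.

\bibitem{Contreras}
G.~Contreras, \emph{Geodesic flows with positive topological entropy,
twist maps and hyperbolicity}, Ann. of Math. (2) \textbf{172} (2010),
761--808.

\bibitem{FHT-Book}
Y.~F\'elix, S.~Halperin, and J.-C. Thomas, \emph{Rational homotopy
theory}, Graduate Texts in Mathematics, vol.~205, Springer, 2001.

\bibitem{FHT-Annals}
Y.~F\'elix, S.~Halperin, and J.-C. Thomas, \emph{Exponential growth and
an asymptotic formula for the ranks of homotopy groups of a finite
$1$-connected complex}, Ann. of Math. (2) \textbf{170} (2009),
443--464.

\bibitem{FHT-Free}
Y.~F\'elix, S.~Halperin, and J.-C. Thomas, \emph{On the growth of the
homology of a free loop space}, Pure Appl. Math. Q. \textbf{9} (2013),
167--187.

\bibitem{FMT}
Y.~F\'elix, L.~Menichi, and J.-C. Thomas, \emph{Gerstenhaber duality in
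Hochschild cohomology}, J. Pure Appl. Algebra \textbf{199} (2005),
43--59.

\bibitem{FOT}
Y.~F\'elix, J.~Oprea, and D.~Tanr\'e, \emph{Algebraic models in
geometry}, Oxford University Press, 2008.

\bibitem{Gromov}
M.~Gromov, \emph{Homotopical effects of dilatation}, J. Differential
Geom. \textbf{13} (1978), 303--310.

\bibitem{Gulliksen}
T.~H. Gulliksen, \emph{A proof of the existence of minimal $R$-algebra
resolutions}, Acta Math. \textbf{120} (1968), 53--58.

\bibitem{Halperin}
S.~Halperin, \emph{Universal enveloping algebras and loop space
homology}, J. Pure Appl. Algebra \textbf{83} (1992), 237--282.

\bibitem{HalperinVigue}
S.~Halperin and M.~Vigu\'e-Poirrier, \emph{The homology of a free loop
space}, Pacific J. Math. \textbf{147} (1991), 311--324.

\bibitem{HuangTheriault}
R.~Huang and S.~Theriault, \emph{Exponential growth in the rational
homology of free loop spaces and in torsion homotopy groups}, preprint,
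2021.

\bibitem{Jones}
J.~D.~S. Jones, \emph{Cyclic homology and equivariant homology},
Invent. Math. \textbf{87} (1987), 403--423.

\bibitem{Keller}
B.~Keller, \emph{Derived invariance of higher structures on the
Hochschild complex}, preprint, 2003.

\bibitem{Lambrechts-Coformal}
P.~Lambrechts, \emph{On the Betti numbers of the free loop space of a
coformal space}, J. Pure Appl. Algebra \textbf{161} (2001), 177--192.

\bibitem{Lambrechts-Sum}
P.~Lambrechts, \emph{The Betti numbers of the free loop space of a
connected sum}, J. London Math. Soc. (2) \textbf{64} (2001), 205--228.

\bibitem{Tate}
J.~Tate, \emph{Homology of Noetherian rings and local rings}, Illinois
J. Math. \textbf{1} (1957), 14--27.

\bibitem{Vigue}
M.~Vigu\'e-Poirrier, \emph{Homotopie rationnelle et croissance du
nombre de g\'eod\'esiques ferm\'ees}, Ann. Sci. \'Ecole Norm. Sup. (4)
\textbf{17} (1984), 413--431.

\bibitem{VigueSullivan}
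M.~Vigu\'e-Poirrier and D.~Sullivan, \emph{The homology theory of the
closed geodesic problem}, J. Differential Geom. \textbf{11} (1976),
633--644.

\end{thebibliography}

\end{document}
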